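\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\br}[1]{\langle #1 \rangle}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\rem}{\mathrm{Rem}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title[The Calder\'on problem for Dirac operators]{Carleman Estimates on Products and the Calder\'on Problem for Dirac Operators}
\author{Claude}
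\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in dimensions $n \geq 3$, Cauchy data on any open subset of the boundary determine a smooth operator of Dirac type, together with the manifold, the bundles and the elliptic boundary condition on the inaccessible part, up to natural equivalence. The rank and the lower order terms are arbitrary, and there are no analyticity or geometric assumptions. The main tool is a Carleman estimate for a pair of equations on a product space.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the inverse boundary problem for Dirac operators, in the case where neither the geometry nor the potentials are known and only a small part of the boundary is accessible.

For the Pauli Dirac operator in a domain of $\R^3$, Nakamura and Tsuchida \cite{NT} recovered a smooth magnetic field and electric potentials from full boundary data. Salo and Tzou \cite{ST1} introduced a Carleman estimate approach and treated Lipschitz coefficients. One of their motivations was to obtain partial data results for elliptic systems, and in \cite{ST2} they proved an analog for Dirac of the theorem of Kenig, Sj\"ostrand and Uhlmann \cite{KSU}. There the input is given on the whole boundary and the output is measured on a front face. This approach requires a limiting Carleman weight, which restricts both the measurement set and the metric \cite{DKSaU}.

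Our aim is to remove these restrictions. Let $M$ be a compact connected smooth manifold of dimension $n \geq 3$ with nonempty boundary, and let $E$, $F$ be complex vector bundles of rank $N \geq 1$ over $M$. A first order operator $P: C^{\infty}(M,E) \to C^{\infty}(M,F)$ with smooth coefficients will be called a \emph{Dirac operator} if its principal symbol $p$ satisfies
\begin{equation} \label{dirac}
\tilde p(x,\xi)\, p(x,\xi) = \abs{\xi}_g^2 I
\end{equation}
for some Riemannian metric $g$ and some smooth $\tilde p$ which is linear in $\xi$. Nothing is assumed about the zeroth order part. This class contains twisted spin Dirac operators and their chiral halves, $d+d^*$, and the Pauli Dirac operator, each with an arbitrary matrix potential.

In coordinates where $M = \{x_n \geq 0\}$, and in suitable frames,
\begin{equation} \label{normalform}
P = D_n + \gamma(x,D') + V(x), \qquad D = -i\partial,
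\end{equation}
with $\gamma(x,\xi')$ linear in $\xi'$. For real $\xi' \neq 0$ let $E_+(x,\xi')$ be the space of those $c$ for which $e^{-it\gamma(x,\xi')}c$ decays as $t \to \infty$. A smooth subbundle $B \subseteq E|_{\partial M}$ is an \emph{elliptic boundary condition} if $E_x = B_x \oplus E_+(x,\xi')$ for all $x \in \partial M$ and $\xi' \neq 0$. The chiral and MIT bag conditions are examples. Given an open set $\Gamma \subseteq \partial M$, we call a smooth solution of $Pu = 0$ \emph{admissible} if $u|_{\partial M}$ lies in $B$ outside a compact subset of $\Gamma$. The measurements are given by the Cauchy data set
\[
C_P^{\Gamma} = \{ u|_{\Gamma} \,;\, u \text{ is an admissible solution} \}.
\]

\begin{thm} \label{thm:main}
Let $P_j$ be Dirac operators on $M_j$ with elliptic boundary conditions $B_j$, $j = 1,2$. Let $\Gamma$ be a nonempty open subset of both boundaries, over which $E_1 = E_2$ and $B_1 = B_2$. If $C_{P_1}^{\Gamma} = C_{P_2}^{\Gamma}$, then there are a diffeomorphism $\Phi: M_1 \to M_2$ and bundle isomorphisms $J: E_1 \to E_2$, $J': F_1 \to F_2$ covering $\Phi$, all smooth up to the boundary, such that
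\[
P_2 J = J' P_1, \qquad JB_1 = B_2, \qquad \Phi|_{\Gamma} = \mathrm{Id}, \qquad J|_{\Gamma} = I.
\]
\end{thm}

Such transformations preserve $C_P^{\Gamma}$, so nothing more can be determined. Some Dirac operators have no elliptic boundary condition in the above sense. With full data none is needed.

\begin{thm} \label{thm:full}
Let $\Gamma = \partial M_1 = \partial M_2$ and $E_1 = E_2$ over $\Gamma$. If two Dirac operators $P_j$ on $M_j$ have the same Cauchy data, then $P_2 J = J'P_1$ for some $\Phi$, $J$, $J'$ as above, with $\Phi$ and $J$ the identity over $\Gamma$.
\end{thm}

We give two applications. The first is to geometric Dirac operators at one fixed energy.

\begin{thm} \label{thm:geometric}
In Theorem \ref{thm:main} or \ref{thm:full}, let $P_j = \mathsf{D}_j - m$, where $m \in \R$ and $\mathsf{D}_j$ is the Dirac operator of a Clifford module with Clifford connection over $(M_j,g_j)$. Then $\Phi$ is conformal. If $m \neq 0$, then $\Phi$ is an isometry and $J$ intertwines the Clifford multiplications and the connections.
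\end{thm}

The second is to the operator of \cite{NT}, \cite{ST1}, \cite{ST2}. Let $\sigma$ be the vector of Pauli matrices, and put
\[
\mathcal{L}_V = \begin{pmatrix} q_+ I_2 & \sigma \cdot (D+A) \\ \sigma \cdot (D+A) & q_- I_2 \end{pmatrix}, \qquad u = \begin{pmatrix} u_+ \\ u_- \end{pmatrix}.
\]
The boundary condition $u_+ = 0$ of those papers is not elliptic, but our proof covers it.

\begin{thm} \label{thm:pauli}
Let $M \subseteq \R^3$ be the closure of a bounded connected smooth domain, let $\Gamma \subseteq \partial M$ be any nonempty open set, and let $A_j$, $q_{\pm,j}$ be smooth on $M$. Suppose either that $B$ is elliptic, or that $B = \{u_+ = 0\}$ and the $q_{-,j}$ have no zeros on $\partial M$. If $\mathcal{L}_{V_1}$ and $\mathcal{L}_{V_2}$ have the same Cauchy data on $\Gamma$, then $\nabla \times A_1 = \nabla \times A_2$ and $q_{\pm,1} = q_{\pm,2}$.
\end{thm}

The closest earlier result for Dirac operators is due to Valero \cite{V1}, who recovered real-analytic manifolds and twisted spinor bundles under chiral boundary conditions when $m \neq 0$. See \cite{V2} for the massless case. Dirac systems on a known Riemann surface are treated in \cite{AGTU}, and Dirac bundles are recovered from spectral or time domain data in \cite{KL}.

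For second order equations, the recent preprints \cite{O1}, \cite{O2} establish uniqueness from one boundary patch for a smooth metric, and for a metric together with a unitary connection of rank two. These theorems do not apply here, since the Cauchy data of $P$ give only a small part of the Cauchy data of its square. We use none of their results, but several ideas in our proof appear there first: the Green kernel which solves a different equation in each variable, the improvement of a provisional bound on shrinking neighborhoods of the diagonal, the use of solutions as frames and coordinates, and a finite type system for matrix valued first moments. The global argument follows the same pattern as in those papers, which goes back to \cite{LU} and \cite{LLS}.

The main analytic step is different. Instead of continuing the kernel to shrinking spheres, we solve the system $P_{1,x}^t F = f_1$, $P_{2,y} F = f_2$ on a product space, with a weight which is Gaussian near the diagonal. This is modeled on H\"ormander's $L^2$ method \cite{H1} and on approximation on totally real submanifolds \cite{HW}. As in \cite{ST1}, we pass from Laplace to Dirac operators by factorization. The resulting estimates lose powers of the width of the Gaussian. We compensate by treating moments of arbitrarily high order, using division by the Dirac symbol.

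The article is organized as follows. Section \ref{sec:carleman} proves the Carleman estimates, and Section \ref{sec:solutions} constructs solutions on the product. Section \ref{sec:local} shows that equality of two Dirac operators propagates in a coordinate chart. The theorems are proved in Section \ref{sec:global}, using a boundary determination result which is established in Section \ref{sec:boundary}.

\section{Carleman estimates} \label{sec:carleman}

Let $g$ be a complete metric of nonpositive curvature on the unit ball $\B \subseteq \R^n$. In the application it will be a small perturbation of the hyperbolic metric. Let $\rho(x,y)$ be its distance function and $\psi(x) = (1+\rho(x,0)^2)^{1/2}$, so that $\psi$ is strictly convex and $\abs{\nabla \psi} \leq 1$. With $\beta$ a large absolute constant and $c_0, c_1 > 0$, put
\[
\Psi(x,y) = \beta \rho(x,y) + \psi(x) + \psi(y) - c_0, \qquad \Omega = \{ \Psi < c_1 \} \subset\subset \B \times \B.
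\]
For $\tau \geq 1$ let $\chi_{\tau}(t)$ be the positive root of $t = \chi/\tau - 1/\chi$. With $\Lambda$ large, define
\[
\phi(t) = \Lambda \Big( \chi_{\tau}(t) + \frac{1}{c_1-t} \Big), \qquad -c_0 \leq t < c_1.
\]
We write $A \lesssim B$ if $A \leq CB$ with $C$ independent of $\tau$, $\Lambda$ and the functions being estimated. All constants are uniform when the metrics, their inverses and the other coefficients stay bounded in $C^{\infty}$ on a fixed compact set containing the relevant points. From $\chi_{\tau}' = \tau \chi_{\tau}^2/(\tau+\chi_{\tau}^2)$ one obtains
\begin{equation} \label{phi}
\phi, \phi' \gtrsim \Lambda, \quad \phi'' \geq 0, \quad \phi' \leq \phi^2/\Lambda, \quad \abs{\phi^{(k)}} \lesssim (\phi')^{(k+1)/2} \ \ (k \geq 1).
\end{equation}
Set
\[
\ell = \phi(\Psi), \quad \ell_0(x) = \ell(x,x), \quad r(x) = e^{-\ell_0(x)}, \quad \mu(x) = \phi'(\Psi(x,x)).
\]
Then $\ell \geq \ell_0 \gtrsim \Lambda$, and $1/\ell$ is uniformly Lipschitz. In particular $\ell^C e^{-\ell}$ is as small as we wish for $\Lambda$ large. To remove the singularity on the diagonal let $\tilde{\ell} = \ell_0 + \theta(\rho/r)(\ell-\ell_0)$, where $0 \leq \theta \leq 1$ is smooth, vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$. One has $\abs{\nabla \tilde\ell} \lesssim \ell^2$ and $\abs{\nabla^k \tilde{\ell}} \lesssim \ell^{C} (\rho+r)^{1-k}$ for $k \geq 1$. The weight is
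\[
W = W_b = \tfrac{1}{4} \rho^2 e^{2\tilde{\ell}} + b \tilde{\ell}, \qquad 0 \leq b \leq b_0,
\]
with $b_0$ fixed. As $\tau \to \infty$ it stays bounded on $\{\Psi \leq -1\}$, while the width $r$ of the Gaussian $e^{-W}$ tends to zero where $\Psi(x,x) \geq 0$.

Let $g_1$ be a second metric such that for each $k$
\begin{equation} \label{close}
\abs{\nabla^k (g_1-g)(x)} \lesssim r(x)^2 \quad \text{when } (x,x) \in \Omega.
\end{equation}
We consider functions with values in $\C^N \otimes \C^N$. Let $L_1$ act in $x$ on the first factor, with principal part $\Delta_{g_1}$, and let $L_2$ act in $y$ on the second factor, with principal part $\Delta_g$. These operators commute. For $f = (f_1,f_2)$ define
\begin{gather*}
A_1 = e^{-W} L_2 e^W, \qquad A_2 = \tfrac12 e^{-W}(L_2-L_1)e^W, \\
Q(f) = \norm{A_1^* f_1 + A_2^* f_2}^2 + \norm{A_1 f_2 - A_2 f_1}^2.
\end{gather*}
Here $\norm{\,\cdot\,}$ and $(\,\cdot\,|\,\cdot\,)$ refer to $L^2(\Omega, dV_{g_1} dV_g)$. Finally, let
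\[
\lambda = e^{\ell} + e^{2\ell}(\rho + \ell^2 \rho^2), \qquad m = \mu^{1/2} + \rho e^{\ell/2}.
\]
Then $\abs{\nabla W} \lesssim \lambda$, $\abs{\nabla^2 W} \lesssim \lambda^2$ and $\Lambda^{1/2} \lesssim m \lesssim \lambda$.

\begin{prop} \label{prop:carleman}
If $\Lambda$ is large, then for all $\tau \geq 1$ and all $u$, $f$ in $C_c^{\infty}(\Omega)$,
\begin{align}
\norm{e^{\ell/2} \lambda u} &\lesssim \norm{(e^{-W} L_j e^W)^* u}, \quad j = 1,2, \label{single} \\
\norm{m \lambda f}^2 &\lesssim Q(f). \label{pair}
\end{align}
\end{prop}

We begin with the convexity properties of $W^{\flat} = \frac14 \rho^2 e^{2\ell}$. A complex vector $Z$ is called null for $g$ if $g(Z,Z) = 0$, the form being bilinear.

\begin{lemma} \label{lemma:levi}
On $\{\rho \geq r\}$ one has $\abs{\nabla_x W^{\flat}}, \abs{\nabla_y W^{\flat}} \gtrsim \rho e^{2\ell}$. Moreover, the Hessian for $g_1 \oplus g$ satisfies the following for $Z = (Z_1,Z_2)$.
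\begin{enumerate}
\item[(a)] If $Z_1 = 0$ or $Z_2 = 0$, then $\nabla^2 W^{\flat}(Z,\bar Z) \gtrsim e^{2\ell} \abs{Z}^2$.
\item[(b)] If $Z_1$ is null for $g_1$, and $Z_2$ is a complex multiple of a $g$-null vector with imaginary part $\nabla_y W^{\flat}$, then $\nabla^2 W^{\flat}(Z,\bar Z) \gtrsim \rho^2 e^{2\ell} \abs{Z}^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify the tangent spaces at $x$ and $y$ by parallel transport along the geodesic from $x$ to $y$, whose unit tangent is $\omega$. Write $Z_2 - Z_1 = s\omega + v$ with $v \perp \omega$. Then $d\rho(Z) = s$. Since the curvature is nonpositive, the second variation formula gives $\nabla^2 \rho(Z,\bar Z) \geq \abs{v}^2/\rho$ for the metric $g \oplus g$. Put
\[
\kappa = \beta \rho \phi', \qquad \vartheta = \frac{\kappa}{1+\kappa}, \qquad s' = \frac{d\psi(Z_1) + d\psi(Z_2)}{\beta}.
\]
Then $dW^{\flat}(Z) = \frac12 \rho e^{2\ell}(1+\kappa)(s + \vartheta s')$, which proves the gradient bounds. Differentiating $W^{\flat} = \frac14 e^{2(\log \rho + \ell)}$ twice gives, for some $c > 0$,
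\begin{gather*}
\nabla^2 W^{\flat}(Z,\bar Z) \geq \tfrac12 e^{2\ell} \big( I + c\phi' \rho^2 \abs{Z}^2 \big), \\
I = (1+\kappa)\abs{v}^2 - \abs{s}^2 + 2\abs{s+\vartheta s'}^2.
\end{gather*}
Passing to $g_1 \oplus g$ produces an error $O(r^2 \rho e^{2\ell}(1+\kappa) \abs{Z}^2)$, which the term with $\phi'$ absorbs. In case (a), $\abs{s}^2 + \abs{v}^2 = \abs{Z}^2$ and $\abs{s'} \leq 2\abs{Z}/\beta$, so $I \geq \abs{Z}^2/2$.

In case (b) it is enough to show that $I \geq -Cr^2 \abs{Z}^2$. Suppose that $I < 0$. Then $\abs{v} \leq \abs{s}$ and $\abs{s + \vartheta s'} \leq \abs{s}/\sqrt{2}$, so that $\abs{Z_2-Z_1} \leq C\vartheta \abs{Z}/\beta$. Now $Z_2$ is a multiple of $\xi + i\eta$, where $\xi \perp \eta$, $\abs{\xi} = \abs{\eta}$ and $\eta = \omega + O(\vartheta/\beta)$. Writing $Z_1 + Z_2 = S\omega + S'$ with $S' \perp \omega$, we get $\abs{S'} \leq (1+C\vartheta/\beta)\abs{S}$ and $\abs{Z} \leq C\abs{S}$, with absolute constants. Since both vectors are null,
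\[
sS + g(v,S') = g(Z_2,Z_2) - g(Z_1,Z_1) = O(r^2 \abs{Z}^2).
\]
Thus $\abs{s} \leq (1+C\vartheta/\beta)\abs{v} + O(r^2\abs{Z})$. As $\vartheta \leq \min(1,\kappa)$, for $\beta$ large this gives $\abs{s}^2 \leq (1+\kappa)\abs{v}^2 + O(r^2\abs{Z}^2)$.
\end{proof}

\begin{proof}[Proof of \eqref{single}]
For a scalar Laplacian and $A = e^{-W} \Delta e^W$, integration by parts gives the standard inequality
\begin{multline} \label{convex}
\norm{A^* u}^2 \geq ([A,A^*]u|u) \\
= \int 8 \nabla^2 W(\nabla u, \nabla \bar u) + \big( 8\nabla^2 W(\nabla W,\nabla W) - 2\Delta^2 W \big)\abs{u}^2.
\end{multline}
We use this in one variable, the other being fixed. The partial Hessian of $W$ is $\gtrsim e^{2\ell}$, by Lemma \ref{lemma:levi}(a) when $\rho \geq r$ and by direct differentiation when $\rho \leq r$. Also $\abs{\Delta^2 W} \lesssim \ell^C e^{3\ell}$. Integrating $e^{2\ell} (\Delta W)\abs{u}^2$ by parts shows that
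\[
\int e^{4\ell} \abs{u}^2 \lesssim \int e^{2\ell} (\abs{\nabla u}^2 + \abs{\nabla W}^2 \abs{u}^2).
\]
Hence $\norm{A^*u}^2 \gtrsim \int e^{2\ell}(\abs{\nabla u}^2 + \ell^{-4} \lambda^2 \abs{u}^2)$, the gradient being taken in the chosen variable. This absorbs the lower order terms of $L_j$.
\end{proof}

We turn to \eqref{pair}. The two expressions in $Q$ form an elliptic system, and $m$, $\lambda$ vary by bounded factors on balls of radius $c/\lambda$. Interior estimates on these balls give
\begin{equation} \label{elliptic}
\norm{m \nabla f} \lesssim \norm{m\lambda f} + Q(f)^{1/2}.
\end{equation}
Since $m \gtrsim \Lambda^{1/2}$, the estimate \eqref{pair} is stable when $A_j$, $A_j^*$ are changed by terms of size $O(\abs{\nabla f} + \lambda \abs{f})$. We may therefore take $L_j$ scalar, change their lower order terms by bounded ones, and change the density by a smooth positive factor. Expanding the squares gives
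\begin{equation} \label{bochner}
Q(f) = \sum_{j,k} \norm{A_j f_k}^2 + \cB, \qquad \cB = \sum_{j,k} ([A_k,A_j^*]f_j|f_k).
\end{equation}
The principal symbols of $L_1$ and $L_2$ Poisson commute, so the commutators have order at most two.

The main difficulty is near the diagonal, where the positive part of $\cB$ is too small for symbol calculus. There we use an exact computation, related to the energy identities of tensor tomography \cite{PSU} and to the angular estimate in \cite{O1}.

\begin{lemma} \label{lemma:near}
There is $K$ such that, for $\Lambda$ large, \eqref{pair} holds uniformly for all $f$ supported in a set $\{L \leq \ell_0 \leq 4L,\ \rho \leq 2L^{-K}\}$.
\end{lemma}
\begin{proof}
Take $K \geq 3$. In this proof the exponents $C$ do not depend on $K$, and repeated indices are summed.

\emph{Step 1: the model.} Write $y = \exp_x w$ and $w = r(x)z$, where $z \in T_x\B$ is expressed in an orthonormal frame. On the given set $\abs{\ell-\ell_0} \leq 1$, $\lambda \sim \br{z}/r$ and $m \lesssim \mu^{1/2}\br{z}$. Let $\nabla'$ be the horizontal derivative in the variables $(x,w)$. The derivative in $x$ at fixed $y$ is $\nabla' - \partial_w + O(\abs{w}^2)\partial_w$. Thus, modulo bounded first order terms,
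\begin{align*}
L_2 &= \Delta_w + O(\abs{w}^2)\partial_w^2, \\
\tfrac12(L_2-L_1) &= \partial_{w_j} \nabla_j' + c^{jk}(x) \nabla_j' \nabla_k' + O(\abs{w}^2+r^2)\partial_w^2 + O(\abs{w}^2+r^2) \partial_w \nabla'.
\end{align*}
Multiply all functions by $r^{n/2}$ and use the measure $dV_g(x)\,dz$. Put
\[
a_j = \partial_{z_j} + z_j/2, \quad \cN = a_j^* a_j, \quad a^2 = a_j a_j, \quad \ell_j = \nabla_j \ell_0, \quad a_{\ell} = \ell_j a_j.
\]
From now on $\nabla$ is the horizontal covariant derivative in the variables $(x,z)$. It commutes with $a$ and $a^*$, and its curvature is $O(\cN)$. One has $[a_j,a_k^*] = \delta_{jk}$, $[a^2,a_j^*] = 2a_j$, $[a^2,a^{*2}] = 4\cN+2n$ and $z_j a_j = \cN + a^2$. Conjugating $\Delta_w$ and $\partial_{w_j}\nabla_j'$ with the weight $W^0 = \abs{z}^2/4 + b\ell_0$ gives
\[
A_1^0 = r^{-2} a^2, \qquad A_2^0 = r^{-1} a_j \big(\nabla_j + \ell_j(\cN + a^2 + \nu)\big), \qquad \nu = b + n/2.
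\]
Let $\cB^0$ be the commutator form of these operators. Write
\begin{gather*}
f_1 = r^2 v, \qquad f_2 = ru, \qquad q = a^2 u, \\
\cX = \norm{(\cN+1)^{1/2} v} + \norm{(\cN+1)u} + \norm{\nabla u},
\end{gather*}
and call a quantity \emph{small} if it is $O(L^{C-K}\cX^2)$.

Let $\cR^k$ consist of finite sums of terms $c(x,z) \partial_z^{\alpha} \partial_x^{\alpha'}$ such that on our set
\[
\abs{\partial_z^{\delta} \partial_x^{\delta'} c} \lesssim L^C \br{z}^{k-\abs{\alpha}-2\abs{\alpha'}-\abs{\delta}}.
\]
Then $[\cR^k,\cR^l] \subseteq \cR^{k+l-2}$, $r^2A_1^0 \in \cR^2$ and $rA_2^0 \in \cR^3$. The function $W-W^0$ is in $r\cR^3$. Since $r\br{z} \lesssim L^{-K}$, the formulas above give
\[
r^2(A_1-A_1^0) \in r\cR^3, \qquad r(A_2-A_2^0) \in r\cR^4.
\]
It follows that
\[
\cB - \cB^0 = (R_2 v|v) + \re (R_3 u|v) + (R_4 u|u), \qquad R_k \in r\cR^{k+1}.
\]
Both the true and the model commutators have order at most two. Further, $A_1$ contains no $\partial_x$, and the coefficients of $\partial_x^2$ in $A_2$ depend only on $x$. So each term of $R_k$ has order at most two and contains at most $k-2$ derivatives in $x$, whence $\abs{\alpha} + 2\abs{\alpha'} \leq k$. Its coefficient therefore has a spare factor $r\br{z} \lesssim L^{-K}$. After at most one integration by parts we see that $\cB - \cB^0$ is small. For the same reason
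\begin{equation} \label{firstoperator}
\norm{(\cN+1)^{-1/2}(A_1f_1 - a^2 v)} + \norm{rA_1f_2 - q} \lesssim L^{C-K}\cX.
\end{equation}
Also, $\re ((A_j-A_j^0)f_j|a_{\ell}u)$ is small for each $j$. For $j=1$ this follows from \eqref{firstoperator}. For $j = 2$ the operator $R = (A_2-A_2^0)r$ has real leading coefficients, so the third order terms of $a_{\ell}^* R + R^* a_{\ell}$ cancel, and this operator is of the same type as $R_4$.

\emph{Step 2: an identity.} Put $\sigma = \cN+\nu+1$, $u_j^{\pm} = (\nabla_j \pm \ell_j \sigma)u$ and $\tilde v = v + a_{\ell}^* u$. Let $\ell_{jk}$ be the Hessian of $\ell_0$, which is $\gtrsim \mu$. Integration by parts gives
\begin{align}
(u_j^-|u_j^-) &= (u_j^+|u_j^+) + 2(\sigma (\Delta \ell_0) u|u), \label{ibp1} \\
(a_k u_j^-|a_j u_k^-) &= \norm{a_j u_j^+}^2 + 2(\sigma \ell_{jk} a_j u|a_k u) + \mathcal{K}, \label{ibp2} \\
\norm{a_j u_j^-}^2 &= (a_j u_k^+|a_k u_j^+) + 2(\sigma \ell_{jk} a_j u|a_k u) + \mathcal{K}'. \label{ibp3}
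\end{align}
The curvature terms $\mathcal{K}$, $\mathcal{K}'$ are $O(\norm{(\cN+1)u}^2)$, with no power of $L$. We have $A_1^{0*}f_1 + A_2^{0*}f_2 = a^{*2}\tilde v - a_j^* u_j^-$. By the commutation relations and \eqref{ibp2},
\[
\norm{a^{*2}\tilde v - a_j^* u_j^-}^2 = \norm{a^2 \tilde v}^2 + \norm{a_j u_j^+}^2 - 2\re (\tilde v|a_j^* a^2 u_j^-) + \cP,
\]
where
\[
\cP = ((4\cN+2n)\tilde v|\tilde v) - 4\re (\tilde v|a_j u_j^-) + (u_j^-|u_j^-) + 2(\sigma \ell_{jk} a_j u|a_k u) + \mathcal{K}.
\]
Let $\mathcal{E}$ denote any term which is $O(L^C \cX \norm{q})$. Using $a^2 u_j^- = (\nabla_j - \ell_j(\sigma+2))q$, one finds
\begin{align*}
a^2 \tilde v - a_{\ell}^* q &= A_1^0 f_1 + 2a_{\ell}u, \\
a_j u_j^+ + a_{\ell} q &= A_2^0 f_2 + 2a_{\ell}u, \\
(A_2^0 f_1|A_1^0 f_2) &= -(v|a_j^* a^2 u_j^-) + (A_1^0 f_1|a_{\ell}^* q) + \mathcal{E}, \\
(a_{\ell}^* u|a_j^* a^2 u_j^-) &= -(a_j u_j^+|a_{\ell}q) + \mathcal{E}.
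\end{align*}
Insert these in
\[
\cB^0 = \norm{A_1^{0*}f_1 + A_2^{0*}f_2}^2 - \norm{A_1^0f_1}^2 - \norm{A_2^0f_2}^2 - 2\re (A_2^0f_1|A_1^0f_2).
\]
Since $\norm{a_{\ell}^*q}^2 - \norm{a_{\ell}q}^2 = \mathcal{E}$, the result is
\[
\cB^0 = \cP + \sum_{j=1}^2 \big( \norm{A_j^0 f_j + 2a_{\ell}u}^2 - \norm{A_j^0 f_j}^2 \big) + \mathcal{E}.
\]
By Step 1 we may drop the superscripts $0$ with a small error. By \eqref{firstoperator}, $\abs{\mathcal{E}}$ is at most $\norm{A_1f_2}^2$ plus a small term. Therefore \eqref{bochner} gives
\begin{equation} \label{qlower}
Q(f) \geq \cP' - O(L^{C-K}\cX^2), \qquad \cP' = \cP + \norm{A_1f_1 + 2a_{\ell}u}^2.
\end{equation}

\emph{Step 3: positivity.} The form $\cP$ splits along the eigenspaces of $\cN$. Let $\cN u = ku$ and $\cN \tilde v = (k-1)\tilde v$. By convexity, $(\ell_{ij}a_iu|a_ju) \leq k((\Delta \ell_0)u|u)$. Thus \eqref{ibp3} and \eqref{ibp1} give
\[
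\norm{a_j u_j^-}^2 \leq k (u_j^-|u_j^-) + C(k+1)^2\norm{u}^2.
\]
The first two terms of $\cP$ add up to at least $-2\norm{a_ju_j^-}^2/(2k+n-2)$, so
\[
\cP \geq \frac{n-2}{2k+n-2}(u_j^-|u_j^-) + 2(\sigma \ell_{ij}a_iu|a_ju) - C(k+1)^2\norm{u}^2.
\]
We use the second term if $k \geq 1$, and the first term with \eqref{ibp1} if $k=0$. Since $\mu \gtrsim \Lambda$, summing over $k$ gives
\begin{equation} \label{pone}
\cP \gtrsim \norm{\mu^{1/2}(\cN+1)u}^2.
\end{equation}

It remains to control $\cX$. For a real unit vector $e$ let $a_e = e_j a_j$ and $\cN' = \cN - a_e^*a_e$. Then
\[
((4\cN+2n)v|v) - 4\norm{a_e^* v}^2 = ((4\cN'+2n-4)v|v).
\]
Writing $a_e^2$ as $a^2$ minus the transversal terms, and using the Hermite basis, we also have
\[
\norm{(\cN+1)^{1/2}v}^2 \lesssim ((\cN'+1)v|v) + \norm{(\cN+1)^{-1/2}a^2v}^2.
\]
As $n \geq 3$, it follows for functions of $z$ alone and $\xi \in \R^n$ that
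\begin{multline*}
((4\cN+2n)v|v) + \norm{(\cN+1)^{-1/2}a^2v}^2 - 4\abs{(v|\xi_j a_j u)} + \abs{\xi}^2\norm{u}^2 \\
\gtrsim \norm{(\cN+1)^{1/2}v}^2 + \abs{\xi}^2\norm{u}^2.
\end{multline*}
Freeze the coefficients in $x$ by a fixed partition of unity and use Plancherel's theorem. The lower order terms which arise, and the effect of replacing $v$, $\nabla_j u$ by $\tilde v$, $u_j^-$, are $O(L^C \cX \norm{(\cN+1)u})$. With \eqref{firstoperator} and \eqref{pone} we obtain, for $K$ large,
\[
\cX^2 \lesssim \cP' + L^C\norm{(\cN+1)u}^2 \lesssim L^C \cP'.
\]
For $K$ large the error in \eqref{qlower} is thus at most $\cP'/2$, and
\[
Q(f) \gtrsim \norm{\mu^{1/2}\br{z}^2u}^2 + L^{-C}\norm{\br{z}v}^2.
\]
This proves the lemma, since $m\lambda\abs{f_2} \lesssim \mu^{1/2}\br{z}^2\abs{u}$ and $m\lambda\abs{f_1} \lesssim L^{1-K}\br{z}\abs{v}$.
\end{proof}

\begin{proof}[Proof of \eqref{pair}]
Fix $K$ as in Lemma \ref{lemma:near}. Suppose first that $f$ is supported in a ball of radius $L^{-K-3}$, whose center satisfies $\rho \geq \ell_0^{-K}$ and $\ell = L$. Put $h = e^{-2L}$ and take $b = 0$ for the moment. On this ball each derivative of $hW^{\flat}$ is $O(L^C)$, and both partial gradients have length at least $L^{-C}$.

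Let $(\zeta_1,\zeta_2) = \xi - ih\,dW^{\flat}$. The semiclassical principal symbols $\mathsf{a}_1$, $\mathsf{a}_2$ of $h^2A_1$, $h^2A_2$ are independent constant linear combinations of $g_1(\zeta_1,\zeta_1)$ and $g(\zeta_2,\zeta_2)$. The principal symbol of the form $h^3\cB$ is
\[
2h\nabla^2 W^{\flat}(Z,\bar Z), \qquad Z = \bar f_1 \partial_{\xi}\mathsf{a}_1 + \bar f_2 \partial_{\xi}\mathsf{a}_2.
\]
By Lemma \ref{lemma:levi}(b) this is at least $L^{-C}\abs{f}^2$ on $\{\mathsf{a}_1 = \mathsf{a}_2 = 0\}$. The distance from $\xi$ to that set is at most $L^C(\abs{\mathsf{a}_1} + \abs{\mathsf{a}_2})$. Hence for $C'$ large the form
\[
L^{C'} \sum_{j,k} \norm{h^2A_jf_k}^2 + h^3\cB
\]
has principal symbol at least $L^{-C}\br{\xi}^4\abs{f}^2$. By \eqref{bochner} this form is at most $h^3Q(f)$. Its coefficients and their derivatives are bounded by powers of $L$, while $h$ is exponentially small. The elementary proof of G{\aa}rding's inequality, with coefficients frozen on balls of radius $L^{-C''}$, therefore gives
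\[
Q(f) \geq L^{-C}h^{-3}(\norm{f}^2 + \norm{h\nabla f}^2).
\]
This absorbs the terms $O(L^C)(\abs{\nabla f} + \lambda\abs{f})$ caused by $b\ell$. It implies \eqref{pair} for $f$, because $m^2\lambda^2 \leq L^Ch^{-5/2}$.

In general, take a partition $\sum \theta_i^2 = 1$ with bounded overlap. First cut off in $\rho\,\ell_0^K$ between $1$ and $2$. Then divide the inner part dyadically in $\ell_0$, and the outer part into balls as above. The dyadic cutoffs have gradient $O(\mu/\ell_0) = O((\mu/\Lambda)^{1/2})$, by \eqref{phi}. The other cutoffs have gradient $O(\ell^C)$, supported where $m \gtrsim \ell^{-K}e^{\ell/2}$. Thus $\abs{\nabla \theta_i} \lesssim \Lambda^{-1/2}m$ and $\abs{\nabla^2\theta_i} \lesssim \Lambda^{-1/2}m\lambda$. Summing the estimates for $\theta_i f$ gives
\[
\norm{m\lambda f}^2 \lesssim Q(f) + \Lambda^{-1}(\norm{m\nabla f}^2 + \norm{m\lambda f}^2),
\]
and \eqref{elliptic} finishes the proof.
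\end{proof}

\section{Solutions on the product} \label{sec:solutions}

We first record some facts about Dirac operators. If $\tilde P$ has principal symbol $-\tilde p$, then $\tilde PP$ and $P\tilde P$ have principal part $\Delta_g$. Thus solutions have the unique continuation property, from open sets and from open pieces of the boundary. The transpose $P^t$ is again a Dirac operator. The symbol $p$ determines the conformal class of $g$, smoothly, since $\det p$ is a multiple of $\abs{\xi}_g^N$. Any metric in this class may be used in \eqref{dirac}.

If $e_1,\ldots,e_n$ is an orthonormal coframe and the frames are chosen so that $p(e_n) = I$, then \eqref{dirac} says that
\begin{equation} \label{clifford}
p(e_j)p(e_k) + p(e_k)p(e_j) = -2\delta_{jk} I, \qquad j,k < n.
\end{equation}
Since $n \geq 3$, taking traces shows that $I, p(e_1), \ldots, p(e_{n-1})$ are linearly independent over $\C$, also after restriction to any nonzero invariant subspace. In particular $p(\zeta)$ and $\tilde p(\zeta)$ are nonzero for $\zeta \in \C^n \setminus \{0\}$. The matrices in \eqref{clifford} represent a fixed finite group, so by averaging they are locally conjugate to constant ones. Consequently $P$ extends locally across a boundary as a Dirac operator.

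Now let $P_1$, $P_2$ be Dirac operators on $\B$, with the metrics $g_1$, $g$ of Section \ref{sec:carleman}. Let $P_x$ denote $P_1^t$ acting in $x$, and $P_y$ denote $P_2$ acting in $y$. Write
\[
\mathsf{d}F = (P_xF,P_yF), \qquad \norm{F}_{b,s} = \sum_{\abs{\alpha} \leq s} \norm{e^{-W_b}\partial^{\alpha}F}.
\]

\begin{prop} \label{prop:solve}
There are integers $s$, $k_0$, depending only on $n$, with the following property. If $0 \leq b \leq b_0-k_0$, $\Lambda$ is large and $F_0 \in C^{\infty}(\overline{\Omega})$, then there is $F_1 \in C^{\infty}(\Omega)$ with $\mathsf{d}F_1 = \mathsf{d}F_0$ and
\[
\abs{F_1} + \abs{\nabla F_1} \lesssim e^{W_{b+k_0}} \norm{\mathsf{d}F_0}_{b,s}.
\]
\end{prop}
\begin{proof}
We first show that if $L_2h_1 = L_1h_2$ in the sense of distributions, then there is $G$ with
\begin{equation} \label{laplacesolve}
L_1G = h_1, \quad L_2G = h_2, \quad \norm{G}_{b,0} \lesssim \norm{h_1}_{b,0} + \norm{h_2}_{b,0}.
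\end{equation}
Put $d_0u = (A_1u,A_2u)$ and $d_1f = A_1f_2-A_2f_1$, so that $d_1d_0 = 0$. We must solve $d_0u = h$, where $h \in L^2$ and $d_1h = 0$. By \eqref{pair} and the Riesz theorem there is $f$, in the completion of $C_c^{\infty}$ for $Q$, with
\[
d_0d_0^*f + d_1^*d_1f = h, \qquad Q(f) \lesssim \norm{h}^2.
\]
Then $u = d_0^*f$ is a solution, provided that $w = d_1f$ vanishes.

We have $w \in L^2$ and $d_1d_1^*w = (A_1A_1^*+A_2A_2^*)w = 0$. By interior estimates on balls of radius $e^{-3\ell}$, the derivatives of $w$ up to order four are in $e^{C\ell}L^2$. If $k$ is a large fixed number and $w' = e^{-k\tilde\ell}w$, we may therefore integrate by parts without boundary terms and obtain
\[
0 = (d_1^*w|d_1^* e^{-2k\tilde\ell}w) = (e^{-k\tilde\ell}d_1^*e^{k\tilde\ell}w'|e^{k\tilde\ell}d_1^*e^{-k\tilde\ell}w').
\]
Both factors equal $d_1^*w' + O(\ell^C)(\abs{\nabla w'}+\lambda\abs{w'})$. On the other hand, \eqref{single} and the ellipticity of $d_1^*$ give, as in \eqref{elliptic},
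\[
\norm{e^{\ell/2}\nabla w'} + \norm{e^{\ell/2}\lambda w'} \lesssim \norm{d_1^*w'}.
\]
For $\Lambda$ large these facts force $w' = 0$. This proves \eqref{laplacesolve}.

Let $(f_1,f_2) = \mathsf{d}F_0$, and let $\tilde P_x$, $\tilde P_y$ be the companion operators. By \eqref{single} and the Hahn--Banach theorem we solve $\tilde P_yP_yG_1 = f_1$ and $\tilde P_xP_xG_2 = f_2$, with $\norm{G_j}_{b,0} \lesssim \norm{f_j}_{b,0}$. Put $h_1 = P_yG_1$ and $h_2 = P_xG_2$. With $L_1 = P_x\tilde P_x$ and $L_2 = P_y\tilde P_y$ we have
\[
L_2h_1 = P_yf_1 = P_xf_2 = L_1h_2.
\]
Take $G$ from \eqref{laplacesolve} and set $F_1 = \tilde P_x\tilde P_yG$. Then $P_xF_1 = \tilde P_yh_1 = f_1$, and similarly $P_yF_1 = f_2$.

The weights vary by $O(1)$ on balls of radius $e^{-3\ell}$, so an interior elliptic estimate only increases $b$ by a fixed amount. We use such estimates in one variable for $G_1$ and $G_2$, and in both variables for $(L_1+L_2)G = h_1+h_2$ and for $\mathsf{d}F_1 = \mathsf{d}F_0$. Sobolev embedding then gives the stated bound.
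\end{proof}

\section{Local uniqueness} \label{sec:local}

We identify operators with their distribution kernels. Thus $PG$ means that $P$ acts on $G(x,y)$ in $x$, and $GP$ means that $P^t$ acts in $y$.

\begin{prop} \label{prop:local}
Let $P_j = D_n + \gamma_j(x,D')$ be Dirac operators without zeroth order terms in a connected open set $U \subseteq \R^n$, and let $G_j$ be kernels on $U \times U$ with $P_jG_j = G_jP_j = I$. Suppose that there are solutions $u_j^a$ of $P_ju_j^a = 0$ and vectors $c_a \in \C^N$, $1 \leq a \leq n$, such that
\begin{equation} \label{gauge}
\re (c_a \cdot u_1^a) = \re (c_a \cdot u_2^a) \quad \text{in } U,
\end{equation}
and that these $n$ functions have independent differentials. If $P_1 = P_2$ and $u_1^a = u_2^a$ in a nonempty open set $\omega$, and $G_1 = G_2$ in $\omega \times \omega$, then $P_1 = P_2$ in $U$.
\end{prop}

We may assume that $\omega$ is a component of the interior of $\{P_1 = P_2\}$, since the other equalities spread to such a component by unique continuation. For $z \in \omega$ let $B(z,\eps)$ be the ball for the constant metric $g_2(z)$, where the metrics are normalized by $g_j^{nn} = 1$. It is enough to find $\delta > 0$ such that
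\begin{equation} \label{enlarge}
B(z,\eps) \subseteq \omega \quad \Longrightarrow \quad B\big(z,\tfrac{1-\delta}{1-2\delta}\,\eps\big) \subseteq \omega
\end{equation}
for all small $\eps$, uniformly for $z$ in a compact subset of $U$. Indeed, a maximal ball centered near a boundary point of $\omega$ in $U$ would contradict \eqref{enlarge}.

We transfer the problem to the setting of Section \ref{sec:carleman}. After an affine change which preserves the form of $P_j$, we have $z=0$ and $g_2(0)$ is Euclidean. Dilate $B(0,\eps)$ to the unit ball, and replace the operators by $p_j(\eps\theta(x)x,D)$, where $\theta \in C_c^{\infty}(\R^n)$ equals $1$ for $\abs{x} \leq 5$. These are Dirac operators on $\R^n$ which equal $p_0(D) = p_j(0,D)$ near infinity. For $\abs{x},\abs{y} \leq 5$, the rescaled kernels are uniformly $O(\abs{x-y}^{1-n})$, since $G_j$ differs from a parametrix by a smooth kernel. The solutions $\eps^{-1}(u_j^a(\eps x)-u_j^a(0))$ are bounded in $C^{\infty}$ and still satisfy \eqref{gauge}.

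Next apply the inversion $x \mapsto (1-\delta)x/\abs{x}^2$, with $0 < \delta < 1/10$. With $\hat x = x/\abs{x}$ one has
\[
p_0(\xi - 2(\hat x \cdot \xi)\hat x) = -p_0(\hat x)\tilde p_0(\xi)p_0(\hat x).
\]
So after multiplying both operators by $\abs{x}^{-2}p_0(\hat x)^{-1}$ on the left and by $p_0(\hat x)^{-1}$ on the right, their principal symbols are constant near $0$. We cut off their zeroth order terms near $0$. This gives smooth Dirac operators on $\{\abs{x} \leq 2\}$, again called $P_j$. They represent the original operators for $\abs{x} \geq 1/4$, and their conformal classes tend to the Euclidean one as $\eps \to 0$. The difference
\[
H = P_1 - P_2
\]
is $O(\eps)$ in $C^{\infty}$ and vanishes for $\abs{x} \geq 1-\delta$. We must show that it vanishes for $\abs{x} \geq 1-2\delta$.

Let $g_1$ and $g$ be the nearly Euclidean metrics of $P_1$ and $P_2$, multiplied by $4(1-\abs{x}^2)^{-2}$. For small $\eps$, the metric $g$ is uniformly equivalent to the hyperbolic metric and has curvature $-1+O(\eps)$ on $\B$. Constants below are independent of $\eps$ and $z$.

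The next lemma is the only place where the kernels $G_j$ are used. The extension from a cross by doubly orthogonal bases goes back to \cite{Z}, and was applied to mixed Green kernels in \cite{O1}. We need the three ball inequality
\[
\norm{u}_{L^2(B_s)} \lesssim \norm{u}_{L^2(B_1)}^{1-\alpha}\norm{u}_{L^2(B_2)}^{\alpha}, \qquad 1 < s < 2,
\]
for solutions of a system with principal part a Laplacian. Here $\alpha = \alpha(s) < 1$, and $\alpha(s) \to 0$ as $s \to 1$. It follows from the classical Carleman estimate with weight $e^{-C\abs{x}^2}$ \cite[Chapter XXVIII]{H2}, uniformly for bounded families of coefficients.

\begin{lemma} \label{lemma:cross}
There is $R$, independent of $\delta$ and $\eps$, and there are kernels $T_0$, $S_0$ on $\{(x,y) \in \B \times \B \,;\, \rho(x,0) > 2R\}$ with
\[
P_1T_0 - S_0P_2 = H.
\]
On their supports $\rho(x,y) \leq R$, and $x$ stays in a compact subset of $\B$ depending only on $\delta$. They are locally bounded as distributions, uniformly in $\eps$.
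\end{lemma}
\begin{proof}
Let $x_0,y_0 \in \{3/4 < \abs{x} < 1\}$ and $d = \abs{x_0-y_0}$, and suppose that $1-\abs{x_0} < td$ with $t$ small. Let $X_0 \subseteq X' \subseteq X$ be the balls with center $(1+d/100)\hat x_0$ and radii $d/100$, $(1/100+2t)d$ and $d/50$. Join $y_0$ to a point $y_1$ with $\abs{y_1} = 1+d/10$, by a path of length $O(d)$ in $\{3/4 \leq \abs{y} \leq 5/4,\ \abs{y-x_0} \geq d/2\}$. If also $1-\abs{y_0} < td$, take the radial path. Let $Y$ and $Y'$ be its neighborhoods of radii $d/100$ and $d/200$, and let $Y_0 = B(y_1,d/200)$. Then $X \cap Y = \emptyset$, and $X_0$, $Y_0$ lie outside $\B$.

Restriction to $Y_0$ is injective and smoothing on the $L^2$ solutions of $P_2^t\varphi = 0$ in $Y$. Hence these have an orthonormal basis $\varphi_k$ which is orthogonal in $L^2(Y_0)$, with norms $s_k$ there, and $s_k$ decays faster than any power of $k$. The functions
\[
\mathsf{c}_k(x) = s_k^{-2}\int_{Y_0} G_1(x,y)\overline{\varphi_k(y)}\,dy
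\]
solve $P_1\mathsf{c}_k = 0$ and are $O(s_k^{-1})$ in $X$. For $x \in X_0$ they are the coefficients of $G_2(x,\cdot)$ in the basis $\varphi_k$, and so are $O(1)$. The three ball inequality gives $\mathsf{c}_k = O(s_k^{-\alpha})$ in $X'$, where $\alpha \to 0$ as $t \to 0$. Applied along a chain of boundedly many balls, it gives $\varphi_k = O(s_k^{\alpha'})$ in $Y'$ with a fixed $\alpha' > 0$. By scaling, the exponents do not depend on $d$. Fix $t$ so that $\alpha < \alpha'$. Then
\[
K(x,y) = \sum_k \mathsf{c}_k(x)\varphi_k(y)^t
\]
converges in $X' \times Y'$, with bounds uniform in $\eps$, and $P_1K = KP_2 = 0$. It equals $G_2$ on $X_0 \times Y'$ and $G_1$ on $X_0 \times Y_0$, hence $G_1$ on $X' \times Y_0$.

Near $(x_0,y_0)$, $K(\cdot,y)$ is thus the unique continuation of $G_2(\cdot,y)$ from outside $\B$ along the radial segment to $x$. If also $1-\abs{y_0} < td$, then $K(x,\cdot)$ is the radial continuation of $G_1(x,\cdot)$. So these local kernels, and those obtained by exchanging the roles of the variables, fit together on the set where $\min(1-\abs{x},1-\abs{y}) < t\abs{x-y}$. They equal $G_1 = G_2$ when $\abs{x},\abs{y} > 1-\delta$.

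The hyperbolic distance has hyperbolic cosine $1 + 2\abs{x-y}^2/((1-\abs{x}^2)(1-\abs{y}^2))$. Hence for $R$ large, $K$ is defined when $\rho(x,0) > 2R$ and $R-3 < \rho(x,y) < R+1$. Use a cutoff in $\rho$ to form a convex combination $\tilde K$ which equals $G_2$ for $\rho \leq R-5/2$ and $K$ for $\rho \geq R-2$. Then $P_1\tilde K$ and $\tilde KP_2$ vanish for $\rho > R-2$, and we extend them by zero. The kernels $T_0 = I-\tilde KP_2$ and $S_0 = I-P_1\tilde K$ have the required properties.
\end{proof}

We now fix the parameters. Choose $c_0$ so that $\Psi \leq -2$ when $\rho(x,0) \leq 2R+2$ and $\rho(x,y) \leq R$. Then choose $\delta$ so that $\Psi(x,x) \geq 0$ for $\abs{x} \geq 1-2\delta$. Choose $c_1$ so that $\Psi \leq c_1-1$ on the supports of $T_0$, $S_0$ and $H$. Let $b_0 = 2k_0+3$. We shall prove for arbitrarily large $\tau$ that the coefficients of $H$ satisfy
\begin{equation} \label{bootstrap}
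\abs{H(x)} \leq e^{-b_0\ell_0(x)} \quad \text{when } (x,x) \in \Omega.
\end{equation}
Assume this for one value of $\tau$. Since $H$ is bounded in $C^{\infty}$, interpolation on balls of radius $\ell_0^{-3}$ gives $\abs{\partial^{\alpha}H} \lesssim e^{-b\ell_0}$ for every $\alpha$ and every $b < b_0$. In particular \eqref{close} holds. We fix $\Lambda$ large enough for Proposition \ref{prop:solve} and Lemma \ref{lemma:propagate} below. From now on constants may depend on $\Lambda$, but not on $\tau$.

Consider the annulus $\cD = \{x \,;\, -1 < \Psi(x,x) < c_1\}$, and put
\[
\abs{f}_{b,s} = \sum_{\abs{\alpha} \leq s}\norm{e^{-b\ell_0}\partial^{\alpha}f}_{L^2(\cD)}.
\]
For a distribution $u$ in $\cD$, depending on the parameters, write $u \in \cO_b$ if for each $b' < b$ there are uniform $s$, $C$ such that $\abs{\br{u,f}} \leq C\abs{f}_{b',s}$ for all $f \in C_c^{\infty}(\cD)$. Informally, $u$ has size $r^b$ in a negative Sobolev norm. The class $\cO_b$ is preserved by differential operators with uniformly smooth coefficients, and multiplication by a coefficient of $H$ maps it to $\cO_{b+b_0}$. Since $\chi_{\tau}(t) \leq 1/\abs{t}$ for $t<0$, the function $\ell_0$ is uniformly bounded near the inner boundary of $\cD$.

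\begin{lemma} \label{lemma:moments}
There are differential operators $T$, $S$ in $\cD$, of order bounded in terms of $n$ and with coefficients in $\cO_{b_0-k_0}$, such that $P_1T-SP_2-H$ has coefficients in $\cO_{2b_0}$.
\end{lemma}
\begin{proof}
Let $\theta(x)$ vanish for $\rho(x,0) \leq 2R+1$ and equal $1$ for $\rho(x,0) \geq 2R+2$. Then
\[
P_1(\theta T_0) - (\theta S_0)P_2 = \theta H + E_0, \qquad E_0 = [P_1,\theta]T_0.
\]
All these kernels have compact support in $\Omega$, and $\Psi \leq -2$ on the support of $E_0$. Thus $\br{\theta H+E_0,F} = 0$ whenever $\mathsf{d}F = 0$ in $\Omega$.

Let $b = b_0-k_0$, let $k = 2b_0+s$ with $s$ as in Proposition \ref{prop:solve}, and take
\[
F_0(x,y) = \sum_{\abs{\alpha} \leq k} f_{\alpha}(x)(y-x)^{\alpha}, \qquad f_{\alpha} \in C_c^{\infty}(\cD).
\]
Let $F_1$ be given by Proposition \ref{prop:solve}. Since $F_0 = 0$ on $\{\Psi < -1\}$, we have $\br{H,F_0} = \br{\theta H+E_0,F_1}$. On the diagonal $W_{b_0} = b_0\ell_0$. On $\{\Psi < -1\}$ the weight is bounded and $\mathsf{d}F_1 = 0$, so all derivatives of $F_1$ are controlled near the support of $E_0$. Using \eqref{bootstrap} we get $\abs{\br{H,F_0}} \lesssim \norm{\mathsf{d}F_0}_{b,s}$.

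Expand $\mathsf{d}F_0$ in $y$ around $x$ by Taylor's formula. Since $\rho^{k-s}e^{-W_b} \lesssim r^{b+k-s} \leq r^{2b_0}$,
\[
\abs{\br{H,F_0}} \lesssim \sum_{\abs{\alpha}<k} \big\lvert (\partial_y^{\alpha}\mathsf{d}F_0)|_{y=x} \big\rvert_{b,s} + \sum_{\abs{\alpha} \leq k}\abs{f_{\alpha}}_{2b_0,s+1}.
\]
By the Hahn--Banach theorem there are differential operators $T$, $S$ of order less than $k$ with coefficients in $\cO_b$, and $E'$ of order at most $k$ with coefficients in $\cO_{2b_0}$, such that
\[
\br{H,F_0} = \br{T,P_xF_0} - \br{S,P_yF_0} + \br{E',F_0}.
\]
An operator of order at most $k$ is determined by its pairings with these $F_0$. Hence $H = P_1T-SP_2+E'$.
\end{proof}

A first order system is said to be of \emph{finite type} if its principal symbol is injective at every nonzero complex covector. By the Nullstellensatz there is then $k$ such that all derivatives of order $k$ of the unknown are combinations, with smooth coefficients, of lower derivatives and of derivatives of the right hand side (compare \cite{Sm}). The vector of derivatives of order less than $k$ thus satisfies a linear ordinary differential equation along any vector field. This is uniform when the symbols range over a compact set of finite type symbols, as they do below.

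\begin{lemma} \label{lemma:propagate}
Let $\mathcal{A}$ be either $P_2$ or a finite type system with uniformly smooth coefficients on $\overline{\cD}$. Let $u \in \cO_0$, and suppose that $u$ satisfies the bounds defining $\cO_1$ with constants which may depend on $\tau$. If $\mathcal{A}u \in \cO_b$ and $1 \leq b \leq 2b_0$, then $u \in \cO_b$.
\end{lemma}
\begin{proof}
In the finite type case use the differential equation along the geodesic rays from $0$. Given a test function, solve the transposed equation with zero data on the inner boundary. As $e^{-b'\ell_0}$ decreases along the rays for $b' \geq 0$, the solution operator is bounded for the norms $\abs{\,\cdot\,}_{b',s}$. There is no contribution from the outer boundary, where $e^{-\ell_0/2}$ vanishes to infinite order. Pairing with the equation proves the claim.

Let $\mathcal{A} = P_2$ and $1/2 < b' < b$. Since $u \in \cO_0$, it suffices to consider test functions $f$ supported in $\{\Psi(x,x) \geq -1/2\}$. Define $\ell_0^{\eta}$ like $\ell_0$ but with $c_1+\eta$ in place of $c_1$, and put $w = \frac12\ell_0 + (b'-\frac12)\ell_0^{\eta} \leq b'\ell_0$. Let $w'$ be its derivative with respect to $\Psi(x,x)$. By \eqref{phi}, in $\cD$ we have $\nabla^2w \gtrsim w' \gtrsim \Lambda$, $\abs{\nabla w} \sim w'$ and $\abs{\Delta^2w} \lesssim (w')^{5/2}$, with constants independent of $\Lambda$ and of small $\eta > 0$. Thus \eqref{convex} and duality solve $P_2^t\tilde P_2^tv' = f$ with $\norm{e^{-w}v'} \lesssim \norm{e^{-w}f}$.

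Put $v = \tilde P_2^tv'$. Away from the inner boundary, interior estimates bound the derivatives of $v$ by those of $f$ with the same weight, up to powers of $\ell_0$. If $\theta$ is a cutoff which vanishes near the inner boundary and equals $1$ for $\Psi(x,x) \geq -3/4$, then
\[
\br{u,f} = \br{P_2u,\theta v} - \br{u,[P_2^t,\theta]v}.
\]
The integration by parts is allowed, because $w - \ell_0/2$ is bounded for fixed $\tau$ and $\eta$. The right hand side is $\lesssim \sum_{\abs{\alpha} \leq s}\norm{e^{-w}\partial^{\alpha}f}$ for some $s$. Now let $\eta \to 0$.
\end{proof}

\begin{lemma} \label{lemma:algebra}
The coefficients of $H$ belong to $\cO_{2b_0-k_0}$.
\end{lemma}
\begin{proof}
Write $\equiv$ for equality modulo $\cO_{2b_0-k_0}$. We return to the coordinates and frames used before the inversion, which does not affect the classes $\cO_b$. Let $P = P_2 = D_n+\gamma(x,D')$. Here $g(\xi) = g^{ij}\xi_i\xi_j$ is normalized by $g^{nn} = 1$, so that $\tilde p + \gamma$ is scalar. Put $P' = \tilde p(x,D)$ and $L = P'P$.

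Since $HT \equiv 0$, Lemma \ref{lemma:moments} gives $PT-SP \equiv H$. Every operator is uniquely the sum of a left multiple of $P$ and a tangential operator, that is, one without $D_n$. We replace $T$ by its tangential part. As $H$ is tangential, we obtain
\begin{equation} \label{lax}
[P,T] \equiv H.
\end{equation}
For a matrix polynomial in $\xi$, let $\rem$ denote the corresponding remainder modulo left multiples of $p$.

We need two algebraic facts. Let $\kappa(\xi)$ be a nonzero complex linear form, and note that $g(\xi)$ is irreducible because $n \geq 3$.
\begin{enumerate}
\item[(i)] If $\rem(\kappa t) = 0$, then $\rem\,t = 0$.
\item[(ii)] If $t$ is linear and $\rem(\kappa t) = \rem\,c$ for a scalar quadratic form $c$, then $\rem\,t = \rem(v \cdot \xi)$ for some $v \in \C^n$.
\end{enumerate}
For (i), if $\kappa t = ep$ then $\kappa t\tilde p = eg$, so $\kappa$ divides $e$. For (ii), we have $\kappa t\tilde p - c\tilde p = eg$, so $g$ divides $c\tilde p$ on the hyperplane $\kappa = 0$. The entries of $\tilde p$ have no common factor there, since $\tilde p(\zeta) \neq 0$ for $\zeta \neq 0$. Hence $c$ is the sum of a multiple of $g$ and some $\kappa\,(v \cdot \xi)$, and (i) applies. Similarly, a scalar quadratic form has zero remainder only if it is a multiple of $g$.

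Suppose that $T$ has order $k \geq 1$ and principal symbol $t$. By \eqref{lax}, $[\gamma,t] \equiv 0$, so $[P',T]$ has order $k$ modulo $\cO_{2b_0-k_0}$. Also $[L,T] \equiv P'H + [P',T]P$. Let $h$ be the symbol of $H$. The terms of order $k+1$ give
\begin{equation} \label{transport}
\rem(2g^{ij}\xi_iD_jt) + \mathcal{M}t \equiv \begin{cases} 0, & k \geq 2, \\ \rem(\tilde ph), & k = 1, \end{cases}
\end{equation}
where $\mathcal{M}$ is a linear map on the coefficients of $t$, smooth in $x$. If $k \geq 2$, this system is of finite type by (i). So $t \equiv 0$ by Lemma \ref{lemma:propagate}, and we may drop this term from $T$. After finitely many steps $k = 1$.

We now use that $P_1$ is also a Dirac operator. From $\tilde p_1(p+h) = g_1$ we get
\[
\tilde ph = (g_1-g) - (\tilde p_1-\tilde p)p - (\tilde p_1-\tilde p)h,
\]
and so $\rem(\tilde ph) \equiv \rem(g_1-g)$. Write $t = \rem(v \cdot \xi) + t^{\perp}$, where $v$ is a complex vector field and $t^{\perp}$ lies in a smooth complement of the symbols $\rem(v \cdot \xi)$. The first part is the symbol of $v \cdot D - v^nP$, and
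\[
[L,v^nP] = (Lv^n - v^nPP')P
\]
is a first order operator times $P$. Thus \eqref{transport} becomes
\[
\rem(2g^{ij}\xi_iD_jt^{\perp}) + \mathcal{M}t^{\perp} \equiv \rem(g_1-g+i\{g,v \cdot \xi\}).
\]
Modulo remainders of scalar quadratic forms, this is a system for $t^{\perp}$ alone, of finite type by (ii). Hence $t^{\perp} \equiv 0$, and $g_1-g+i\{g,v \cdot \xi\}$ is $\equiv$ a multiple of $g$. Both metrics are real, so the imaginary part is the conformal Killing equation for $\re v$. This is of finite type, again because $g$ is irreducible. Thus $\re v \equiv 0$. Modulo left multiples of $P$ we now have
\[
T \equiv X \cdot \partial + t_0,
\]
where $X$ is a real vector field and $t_0$ a matrix.

Finally, let $P_ju_j = 0$, where the $u_j$ are bounded in $C^{\infty}$ and agree in the known ball. Then $P(u_1-u_2) = -Hu_1$, so $u_1-u_2 \in \cO_{b_0}$ by Lemma \ref{lemma:propagate}. By \eqref{lax},
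\[
P(u_1-u_2+Tu_2) \equiv -H(u_1-u_2) \equiv 0,
\]
and the same lemma gives $Tu_2 \equiv u_2-u_1$. Taking constant solutions shows that $t_0 \equiv 0$. Taking $u_j^a$ and using \eqref{gauge} shows that $X \cdot \partial\,\re(c_a \cdot u_2^a) \equiv 0$ for all $a$, so that $X \equiv 0$. Hence $T \equiv 0$, and $H \equiv 0$ by \eqref{lax}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
For small $\eps$, \eqref{bootstrap} holds with $\tau = 1$, since $H = O(\eps)$ and $\ell_0$ is then bounded on the support of $H$. Suppose that it holds for some $\tau$.

Note that $2b_0-k_0 > 3b_0/2$. Test the conclusion of Lemma \ref{lemma:algebra} with a mollifier of radius $cr(x)^{\eta}$ centered at $x$, where $\eta > 0$ is small and the mollifier has sufficiently many vanishing moments. Since $H$ is bounded in $C^{\infty}$, this gives $\abs{H} \leq Ce^{-3b_0\ell_0/2}$ where $\Psi(x,x) \geq -1/2$. Elsewhere this bound is trivial, because $\ell_0$ is bounded. Combining it with $\abs{H} \leq C\eps$, we obtain
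\[
\abs{H} \leq C\eps^{1/6}e^{-5b_0\ell_0/4},
\]
with $C$ independent of $\tau$ and $\eps$. Take $\eps$ so small that $C\eps^{1/6} \leq 1$. As $\chi_{5\tau/4} \leq \frac54\chi_{\tau}$, the bound \eqref{bootstrap} then holds for $5\tau/4$.

By induction \eqref{bootstrap} holds for arbitrarily large $\tau$. Since $\chi_{\tau}(t) \geq \sqrt{\tau}$ for $t \geq 0$, it follows that $H = 0$ for $\abs{x} \geq 1-2\delta$. This proves \eqref{enlarge}.
\end{proof}

\section{Uniqueness results} \label{sec:global}

We use the standard theory of elliptic boundary problems \cite{Se}, \cite[Chapter XX]{H2}. Let $C_B^{\infty}$ be the smooth sections with boundary values in $B$, and let $B^t$ be the annihilator of $p(\nu)B$, where $\nu$ is the conormal. Then $B^t$ is elliptic for $P^t$, and the following holds.
\begin{enumerate}
\item[(F)] The kernels of $P$ on $C_B^{\infty}$ and of $P^t$ on $C_{B^t}^{\infty}$ are finite dimensional, and the range of each operator is the annihilator in $C^{\infty}$ of the kernel of the other.
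\end{enumerate}
Moreover, generalized inverses are bounded from $L^q$ to $W^{1,q}$ for $1 < q < \infty$.

Fix two disjoint small closed balls $O_0$, $O_1$ in the interior. Let $u_i$ and $v_i$ be bases of the two kernels. By unique continuation there are dual systems $u_i'$ and $v_i'$ of test sections supported in $O_0$. Define $Gf \in C_B^{\infty}$ by
\[
PGf = f - \sum_i \br{v_i,f}v_i', \qquad \br{u_i',Gf} = 0.
\]
Then $PG = GP = I$ away from $O_0$, and $G^t$ is the corresponding operator for $P^t$. We call $Gf$ a \emph{source solution} if $f$ is smooth and supported in $O_1$. The following is a Runge type lemma, as in \cite{LLS} and \cite{O2}.

\begin{lemma} \label{lemma:runge}
At finitely many distinct interior points outside $O_0 \cup O_1$, the first jets of source solutions are restricted only by the equation $Pu=0$ at those points. At a boundary point $x$ their values fill $B_x$.
\end{lemma}
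\begin{proof}
Let $w$ be a distribution of order at most one, supported at the given points, which annihilates all source solutions. Then $v = G^tw$ vanishes inside $O_1$ and solves $P^tv = w$ outside $O_0$. By unique continuation $v$ is supported, outside $O_0$, at the given points. By ellipticity it has order zero. Thus $w$ is a combination of the components of $Pu$ at those points.

If $c \cdot Gf(x) = 0$ for all source solutions at a boundary point $x$, the same argument shows this for all test sections $f$ in the interior vanishing near $O_0$. By the $L^q$ bound with $q > n$, it holds for all smooth $f$ supported near $x$. Taking $f = Pu$ with $u \in C_B^{\infty}$ supported near $x$, we see that $c$ annihilates $B_x$.
\end{proof}

In particular, near an interior point outside $O_0 \cup O_1$ some $N$ source solutions form a frame, and in this frame $P$ has no zeroth order term. Further source solutions $u^a$, written in this frame, give coordinates $\re(c_a \cdot u^a)$. Otherwise a real vector $X \neq 0$ would annihilate the derivatives of all of them. Then $(X \cdot \xi)I$ would be a left multiple of $p(\xi)$, which is impossible since $p(\xi)$ is invertible for nonzero real $\xi \perp X$. Both nondegeneracy conditions say that a polynomial in the sources and the $c_a$ is nonzero. So they can be met for two operators at once.

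The next result is proved in Section \ref{sec:boundary}.

\begin{prop} \label{prop:boundary}
Assume the conditions of Theorem \ref{thm:main}. Near any point of $\Gamma$ there are boundary coordinates on $M_j$ and frames of $E_j$, which agree over $\Gamma$, and frames of $F_j$, in which the coefficients of $P_1-P_2$ vanish to infinite order on $\Gamma$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: a common open set.} In the coordinates of Proposition \ref{prop:boundary}, extend $P_2$ to $x_n < 0$ as a Dirac operator, and use the same extension for $P_1$. Let $\eta(x') \geq 0$ be a small smooth bump function whose positivity set is a ball. Attach $O = \{-\eta(x') < x_n < 0\}$ to $M_j$, obtaining compact manifolds $\tilde M_j$. The boundary condition, extended independently of $x_n$, remains elliptic.

Let $u_1 \in C_{B_1}^{\infty}(\tilde M_1)$ and $P_1u_1 \in C_c^{\infty}(O)$. The restriction of $u_1$ to $M_1$ is admissible. We replace it by the admissible solution on $M_2$ with the same trace on $\Gamma$. By the equation, the two have the same Taylor series along $\Gamma$ in our chart. This gives $u_2 \in C_{B_2}^{\infty}(\tilde M_2)$ with $u_2 = u_1$ in $O$ and the same source, and the argument is symmetric. Hence the kernels of the two problems have the same restrictions to $O$. So do the kernels of the transposed problems, by (F). Taking $O_0, O_1 \subseteq O$ and the same dual systems, we get $G_1 = G_2$ on $O \times O$.

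\emph{Step 2: the maximal identification.} By an identification we mean a diffeomorphism $\Phi: U_1 \to U_2$ between connected open subsets of the interiors of $\tilde M_j$ which contain $O$, together with isomorphisms $J$, $J'$ such that $P_2J = J'P_1$, all three being the identity over $O$. By unique continuation, an identification relates the source solutions with the same source, their analogs for $P_j^t$, and the kernels $G_j$ away from $O_0$. By Lemma \ref{lemma:runge}, the values of source solutions at distinct points are independent and span the fibers. Therefore any two identifications agree where both are defined, and so do their inverses. Their union $(\Phi,J,J')$ is again an identification. The map $\Phi$ is conformal, say $\Phi^*g_2 = \varkappa^2g_1$.

Suppose that $x_k \in U_1$, $x_k \to x$ and $\Phi(x_k) \to y$, with $x$ and $y$ both interior. We claim that $x \in U_1$. We may assume that $x,y \notin O$. Choose sources which give frames and coordinates both at $x$ and at $y$. In these the two operators live on the same ball and have no zeroth order terms, and we normalize them as in \eqref{normalform}. Near $x_k$, for large $k$, the maps $\Phi$, $J$, $J'$ are the identity. Proposition \ref{prop:local} shows that the operators agree on the whole ball. By unique continuation so do all source solutions. As above, Lemma \ref{lemma:runge} implies that the identity map of the ball is compatible with $\Phi$ and $\Phi^{-1}$. By maximality $x \in U_1$.

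\emph{Step 3: interior points are not sent to the boundary.} Let $u$, $v$ be source solutions for $P_j$ and $P_j^t$. The formula $\xi \mapsto \br{v,p_j(\xi)u}$ defines a vector density, which we write as $Y_j\,dV_{g_j}$. These densities correspond under $\Phi$. Thus $d\Phi(Y_1) = \varkappa^n\,Y_2 \circ \Phi$, and $\abs{Y_1} = \varkappa^{n-1}\abs{Y_2 \circ \Phi}$.

By Lemma \ref{lemma:runge}, no nonzero real covector at an interior point outside $O$ annihilates all the $Y_j$. At a boundary point all $Y_j$ are tangential, by the definition of $B^t$. They do not all vanish there. Otherwise Lemma \ref{lemma:runge} would give $p(\xi)B \subseteq p(\nu)B$ for all $\xi$. Then $B$ would contain an eigenvector of $\gamma(\xi')$. Such a vector lies in $E_+(\xi')$ or $E_+(-\xi')$, contrary to ellipticity.

By compactness, finitely many of the fields have no common zero on $\tilde M_j \setminus O$, for $j = 1,2$. Hence $\varkappa$ and $1/\varkappa$ are bounded. Suppose that $x_k$ tends to an interior point $x$ and $\Phi(x_k)$ to a boundary point $y$. A subsequence of $d\Phi(x_k)$ has an invertible limit, and the pullback of the conormal at $y$ annihilates all $Y_1(x)$. This is impossible. By Step 2, $U_1$ is closed in the interior of $\tilde M_1$, so it is the whole interior. The same holds for $U_2$.

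\emph{Step 4: behavior at the boundary.} Put $w = 1/\varkappa$. The conformal transformation law for the Schouten tensors $\mathsf{S}_j$ reads
\[
\frac{\nabla^2w}{w} - \frac{\abs{\nabla w}^2}{2w^2}g_1 = \Phi^*\mathsf{S}_2 - \mathsf{S}_1,
\]
and the right hand side is bounded. It gives $\abs{\nabla(\abs{\nabla w}^2/w)} \lesssim \abs{\nabla w}$, so $\nabla w$ is bounded. Also, $\nabla d\Phi$ is expressed by $d\Phi$ and $\nabla \log w$. Differentiating these two relations bounds all derivatives of $w$ and $\Phi$. Thus $\Phi$, and likewise $\Phi^{-1}$, is smooth up to the boundary.

Identify the manifolds by $\Phi$, and write both operators as in \eqref{normalform}. Then
\[
\gamma_2(\xi')J = J\gamma_1(\xi'), \qquad p_2(D)J + V_2J - JV_1 = 0.
\]
The second equation and the derivatives of the first form a finite type system. Indeed, a matrix in the kernel of the symbol at $\zeta \neq 0$ has a range which is invariant under $\gamma_2$ and annihilated by $p_2(\zeta)$, so it is zero by the remark after \eqref{clifford}. Integrating along normal lines shows that $J$ is smooth up to the boundary. The same holds for $J^{-1}$ and $J'$.

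Since $\Phi$ is the identity on $O$, it maps $M_1$ onto $M_2$. Let $u_1$, $u_2$ be admissible solutions with the same trace on $\Gamma$. Then $Ju_1$ and $u_2$ agree on the base of $O$, and hence everywhere. So $u_2(\Phi(x)) = J(x)u_2(x)$ for all $x \in \Gamma$ and all admissible $u_2$. By Lemma \ref{lemma:concentrate} below, $u_2(x)$ can be made to tend to any vector of $E_+(x,\xi')$, while $u_2$ tends to zero at any other given point. It follows that $\Phi(x) = x$. Also $J(x) = I$, since $E_x = E_+(x,\xi') \oplus E_+(x,-\xi')$. Finally, $JB_1 = B_2$ outside $\Gamma$ by Lemma \ref{lemma:runge}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:full}]
By means of $p(\nu)$, the boundary values of solutions of $P^tv = 0$ are density valued sections of $E^*|_{\partial M}$. They form exactly the annihilator of the Cauchy data of $P$ \cite{Se}. Hence the Dirac operators $P_j \oplus \overline{P_j^t}$ have the same Cauchy data.

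The decaying subspace of such an operator consists of the pairs $(c,c')$, where $c \in E_+(\xi')$ and $c'$ is an antilinear functional which annihilates $E_+(\xi')$. The graph of a positive definite, density valued Hermitian form on $E|_{\partial M}$ is complementary to this subspace. It is thus an elliptic boundary condition for both operators, and Theorem \ref{thm:main} applies. The resulting isomorphism takes solutions $(u,0)$ to solutions of the same form, since it preserves traces. Their values span $E$ on a dense set, by Lemma \ref{lemma:runge} applied on an extension. The isomorphisms therefore restrict to the first summands.
\end{proof}

For the two applications we need to identify the gauge.

\begin{lemma} \label{lemma:gauge}
Let $\mathsf{D}_1$, $\mathsf{D}_2$ be Dirac operators of Clifford connections over the same Riemannian manifold. Let each $Q_j$ be the sum of an endomorphism commuting with Clifford multiplication and one anticommuting with it. If $(\mathsf{D}_2+Q_2)J = J'(\mathsf{D}_1+Q_1)$, then $J$ and $J'$ are parallel and $Q_2J = J'Q_1$. If the hypothesis holds to infinite order on a hypersurface, so does the conclusion.
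\end{lemma}
\begin{proof}
Let $\mathsf{c}_j$ be the Clifford multiplications and $J_{\pm} = (J \pm J')/2$. The principal symbols give $\mathsf{c}_2J_{\pm} = \pm J_{\pm}\mathsf{c}_1$. The zeroth order terms give
\[
\sum_k \mathsf{c}_2(e_k)\nabla_kJ_+ + \sum_k \mathsf{c}_2(e_k)\nabla_kJ_- + (Q_2J-J'Q_1) = 0.
\]
Consider the commuting involutions $X \mapsto \mathsf{c}_2(e_l)X\mathsf{c}_1(e_l)^{-1}$, $1 \leq l \leq n$. The $k$th term of the first sum has sign $+$ only for $l=k$, and the $k$th term of the second has sign $-$ only for $l=k$. The last term splits into a part with all signs $+$ and a part with all signs $-$. For $n \geq 3$ these patterns are distinct, so every term vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geometric}]
Identify the manifolds by $\Phi$, so that $g_2 = \varkappa^2g_1$. By conformal covariance,
\[
\mathsf{D}_2 - m = \varkappa^{-(n+1)/2}(\mathsf{D}_2'-\varkappa m)\varkappa^{(n-1)/2},
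\]
where $\mathsf{D}_2'$ comes from a Clifford connection for $g_1$. Absorb the powers of $\varkappa$ in $J$ and $J'$. If $m \neq 0$, Lemma \ref{lemma:gauge} shows that $J$ is parallel and $J' = \varkappa J$. Then $\mathsf{c}_2J = \varkappa J\mathsf{c}_1$, and squaring gives $\varkappa = 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pauli}]
Property (F) holds also for $B = \{u_+=0\}$ if $q_- \neq 0$ on the boundary. Indeed, in a collar one can eliminate $u_-$, which leaves the Dirichlet problem for a system with principal part a nonvanishing multiple of $\Delta$. Its parametrix and the interior parametrix of $\mathcal{L}_V$ are pseudolocal, so they patch to left and right parametrices. The transposed problem has the same form. Proposition \ref{prop:boundary}, the interior part of Lemma \ref{lemma:runge}, and Steps 1 and 2 above use only (F), on $M$ and on its small extensions.

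The change of coordinates from Proposition \ref{prop:boundary} fixes $\Gamma$, preserves its sides, and is conformal for the Euclidean metric to infinite order on $\Gamma$. Comparing Taylor coefficients in the normal variable shows that it is the identity to infinite order. The connections $\nabla + iA_j$ are scalar. So by Lemma \ref{lemma:gauge}, the changes of frame agree to infinite order with one scalar function, which equals $1$ on $\Gamma$. After a scalar gauge transformation, which does not change $\nabla \times A_1$ or the data, the potentials agree to infinite order on a piece of $\Gamma$. We can thus extend them, with equal values, to a larger domain in $\R^3$.

The maximal identification is conformal and is the identity on $O$. By Liouville's theorem $\Phi = \mathrm{Id}$, and by Step 2 it is defined in the whole interior. By Lemma \ref{lemma:gauge}, $J$ and $J'$ solve $(D+A_2-A_1)J = 0$. As they equal $I$ in $O$, they are the same nonvanishing scalar function. Hence $A_1-A_2 = J^{-1}DJ$ has zero curl, and $Q_2J = J'Q_1$ gives $q_{\pm,1} = q_{\pm,2}$.
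\end{proof}

\section{Boundary determination} \label{sec:boundary}

It remains to prove Proposition \ref{prop:boundary}. As in \cite{BS} and \cite{ST1}, we use solutions which oscillate along the boundary and decay inside.

Write $P$ as in \eqref{normalform}. For real $\xi' \neq 0$, let $\zeta_n$ be the root of $g(\xi',\zeta_n) = 0$ with positive imaginary part. Then \eqref{dirac} gives
\begin{equation} \label{quadratic}
(\gamma+\zeta_n)(\gamma+\bar\zeta_n) = 0.
\end{equation}
Thus $E_+(\xi') = \ker(\gamma+\zeta_n)$, and $E_-(\xi') := \ker(\gamma+\bar\zeta_n) = E_+(-\xi')$. These spaces are complementary. They have the same dimension, since $S^{n-2}$ is connected.

\begin{lemma} \label{lemma:concentrate}
Let $c(x')$ be a smooth section of $E_+(x',\xi')$ with compact support in a chart of $\Gamma$. There are admissible solutions which have, as $h \to 0$ and to any prescribed order, an expansion
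\[
u \sim \theta(x_n)e^{ix' \cdot \xi'/h}\Big( e^{i\zeta_nx_n/h}c(x') + \sum_{k \geq 1}h^kc_k(x',x_n/h) \Big).
\]
Here $\theta$ is a cutoff equal to $1$ near $0$, and the $c_k(x',t)$ are supported over the support of $c$ and decay exponentially in $t$.
\end{lemma}
\begin{proof}
Taylor expansion of the coefficients in $x_n = ht$ leads to equations $(D_t+\gamma(x',0,\xi'))c_k = f_k$, with $f_k$ known and exponentially decaying. These have exponentially decaying solutions, because $\gamma$ has no real eigenvalues. A truncated sum solves the equation up to a high power of $h$ in any given $C^l$ norm.

By unique continuation, no nonzero element of the kernel of the transposed problem annihilates $P\varphi$ for all smooth $\varphi$ supported in the chart, with arbitrary boundary values. So $P$ is surjective on the sum of $C_B^{\infty}$ and a finite dimensional space of such $\varphi$. By (F) and the open mapping theorem it has a continuous right inverse there, and this removes the error.
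\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
Start with any coordinates and frames which agree over $\Gamma$, and let $H = P_1-P_2$. Suppose that
\[
\gamma_1 - \gamma_2 = x_n^k\,\dot\gamma(x',\xi') + O(x_n^{k+1}),
\]
where either $k=0$, or $k \geq 1$ and $V_1 = V_2 = 0$. We first show that on $\Gamma$
\begin{equation} \label{jet}
\dot\gamma(\xi') = X' \cdot \xi' - X^n\gamma_2(\xi') \quad \text{for a real vector } X = X(x').
\end{equation}

Take $u_2$ from Lemma \ref{lemma:concentrate}, and let $u_1$ be the admissible solution with the same trace. Each $C^l$ norm of $u_1$ is bounded by a power of $1/h$. This follows from (F), since elements of the kernel are determined by their traces in the chart. Let $v$ be a truncated expansion of the same kind for $P_1^t$, with frequency $-\xi'$. Its leading coefficient $c'$ is an arbitrary test section of the annihilator of $E_{+,1}(\xi')$. Since $u_1 = u_2$ on $\Gamma$,
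\[
-\int v \cdot Hu_2\,dx = \int v \cdot P_1(u_1-u_2)\,dx = \int P_1^tv \cdot (u_1-u_2)\,dx,
\]
and this vanishes to as high an order in $h$ as we wish. The leading term on the left has order $h^k$. Its coefficient is the integral over $\Gamma$ of $c' \cdot \dot\gamma c$ times a nonvanishing function. Hence
\[
\dot\gamma(\xi')E_{+,2}(\xi') \subseteq E_{+,1}(\xi').
\]

If $k=0$, this says that $(\gamma_1+\zeta_{n,2})E_{+,2} \subseteq E_{+,1}$. Since $\gamma_1+\zeta_{n,2}$ is invertible on $E_{-,1}$, we get $E_{+,2} = E_{+,1}$, and likewise for $E_-$. If $k \geq 1$, then $\dot\gamma$ commutes with $\gamma_2$, and the terms of order $x_n^k$ in \eqref{quadratic} show that $(\gamma_2+\re\zeta_n)\dot\gamma$ is a real combination of $I$ and $\gamma_2$. In both cases $\dot\gamma$ acts on $E_{\pm}$ by complex conjugate scalars. Therefore
\[
\dot\gamma(\xi') = \alpha(\xi')I + \alpha'(\xi')\gamma_2^{\circ}(\xi'),
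\]
where $\alpha$, $\alpha'$ are real and $\gamma_2^{\circ}$ is the trace free part. Taking traces shows that $\alpha$ is linear. Then $\alpha'\gamma_2^{\circ}$ is linear, and $\gamma_2^{\circ}$ is an injective linear map on a space of dimension at least two. So $\alpha'$ is constant, which proves \eqref{jet}.

For $k=0$ we have $\gamma_1 = (1-X^n)\gamma_2 + X' \cdot \xi'$, and $1-X^n > 0$ because the spaces $E_+$ agree. In the new coordinates $(x'-x_nX',(1-X^n)x_n)$ on $M_1$, after normalizing $P_1$ again, we get $\gamma_1 = \gamma_2$ on $\Gamma$.

Now apply Lemma \ref{lemma:runge} and the remarks following it to an extension of $M_2$ across $\Gamma$, with sources outside $M_2$. This gives admissible solutions which form a frame near the given point, and admissible solutions $u_2^a$ for which the functions $\re(c_a \cdot u_2^a)$, computed in that frame, are coordinates. On $M_1$ take the solutions with the same traces. In the resulting frames $V_1 = V_2 = 0$. By the equations, $u_1^a$ and $u_2^a$ have the same first jets on $\Gamma$. Thus a further change of coordinates on $M_1$, equal to the identity to first order on $\Gamma$, achieves \eqref{gauge}.

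We claim that now $H$ vanishes to infinite order on $\Gamma$. Suppose that it vanishes to order $k \geq 1$. By \eqref{jet} and the equation for $u_2^a$,
\[
P_1(u_1^a-u_2^a) = -x_n^k\,X \cdot Du_2^a + O(x_n^{k+1}).
\]
Since $u_1^a = u_2^a$ on $\Gamma$, this gives $\partial_n(u_1^a-u_2^a) = -x_n^k\,X \cdot \partial u_2^a + O(x_n^{k+1})$. By \eqref{gauge}, the real vector $X$ annihilates $n$ independent differentials. Hence $X = 0$ and $\dot\gamma = 0$, and the claim follows by induction on $k$.
\end{proof}

\end{document}
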